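\documentclass[11pt]{article}
\usepackage[a4paper,margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,array}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HS}{\mathrm{HS}}
\title{P\'olya's eigenvalue inequalities beyond\\ the Kr\"oger and Berezin--Li--Yau bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
P\'olya conjectured that the Weyl term is a lower bound for the Neumann counting function of every Euclidean domain and an upper bound for the Dirichlet counting function. We improve the universal constants of Kr\"oger and of Berezin, Li and Yau in every dimension $d\ge2$. In the plane we obtain $|\Omega|\mu_k\le6\pi k$ in place of $8\pi k$, and $|\Omega|\lambda_k\ge2.04\pi k$ in place of $2\pi k$. In every dimension the Neumann counting function is at least $1/e$ times the Weyl term, whereas Kr\"oger's factor tends to zero with the dimension. We also prove the conjecture itself, for arbitrary domains, in two new ranges. It holds for the third positive Neumann eigenvalue when $d\ge3$. For $d\ge26$ it holds under both boundary conditions for all $k\le(d/25)^{d/2}$.
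\end{abstract}

\section{Introduction}\label{sec:intro}
Let $\Omega\subset\R^d$, $d\ge2$, be a bounded Lipschitz open set, not necessarily connected. Write $0=\mu_0\le\mu_1\le\cdots$ for its Neumann eigenvalues and $\lambda_1\le\lambda_2\le\cdots$ for its Dirichlet eigenvalues. With $\omega_d$ the volume of the unit ball, put
\[
 N(\mu)=\#\{k\ge0:\mu_k<\mu\},\qquad
 N^D(\mu)=\#\{k\ge1:\lambda_k\le\mu\},\qquad
 W(\mu)=\frac{\omega_d|\Omega|\mu^{d/2}}{(2\pi)^d}.
\]
All three quantities are unchanged when $(\Omega,\mu)$ is replaced by $(s\Omega,\mu/s^2)$.

Szeg\H{o} \cite{Szego} and Weinberger \cite{Weinberger} proved that the ball maximizes $\mu_1$ at fixed volume. Luo and Xie \cite{LX} and Wang \cite{Wang} recently showed that the regular polygon plays the same role among $n$-gons, and Wang proved a stability estimate. These theorems refine the first case of a question about the whole spectrum. P\'olya \cite{Polya} conjectured that $N^D\le W\le N$, or equivalently
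\begin{equation}\label{eq:polya}
 \mu_k\le4\pi^2\Bigl(\frac{k}{\omega_d|\Omega|}\Bigr)^{2/d}\le\lambda_k\qquad(k\ge1).
\end{equation}

The conjecture holds for tiling domains \cite{Polya,Kellner} and for the disk \cite{FLPS}. For arbitrary domains the Neumann inequality was known at $k=1$, by Szeg\H{o} and Weinberger, and at $k=2$, by Bucur and Henrot \cite{BH}. The latter result extends a planar theorem of Girouard, Nadirashvili and Polterovich \cite{GNP}. For all domains and all indices, the bounds of Kr\"oger \cite{Kroger} and of Berezin \cite{Berezin} and Li and Yau \cite{LY} give
\begin{equation}\label{eq:classical}
 N\ge\frac2{d+2}\,W,\qquad N^D\le\Bigl(1+\frac2d\Bigr)^{d/2}W;
\end{equation}
see also Laptev \cite{Laptev}. Our first result improves both constants.

\begin{theorem}[Universal constants]\label{thm:constants}
For every $d\ge2$, every $\Omega$ and every $\mu>0$,
\[
 N(\mu)\ge c_dW(\mu),\qquad
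 c_d=\begin{cases}2/3,&d=2,\\ 3/5,&d=3,\\ 1/e,&d\ge4.\end{cases}
\]
There is $\varepsilon_d>0$, depending only on $d$, such that
\[
 N^D(\mu)\le(1-\varepsilon_d)\Bigl(1+\frac2d\Bigr)^{d/2}W(\mu).
\]
One may take $\varepsilon_2=1/50$.
\end{theorem}

In particular every planar domain satisfies
\[
 |\Omega|\mu_k\le6\pi k,\qquad |\Omega|\lambda_k\ge\frac{100}{49}\pi k\qquad(k\ge1).
\]
The constants in \eqref{eq:classical} are $8\pi$ and $2\pi$, and the conjectured constant is $4\pi$. The next two results reach the conjectured constant.

\begin{theorem}[The third Neumann eigenvalue]\label{thm:third}
Let $B$ be a ball in $\R^d$, $d\ge2$. Every $\Omega$ satisfies
\[
 |\Omega|^{2/d}\mu_3(\Omega)\le4^{2/d}|B|^{2/d}\mu_1(B).
\]
Consequently the Neumann inequality in \eqref{eq:polya} holds at $k=3$ for every $d\ge3$.
\end{theorem}

\begin{theorem}[High dimensions]\label{thm:high}
Let $d\ge26$. For every $\Omega$, both inequalities in \eqref{eq:polya} hold for $1\le k\le(d/25)^{d/2}$.
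\end{theorem}

We do not prove the full conjecture. The planar case of $k=3$ also remains open. There Theorem~\ref{thm:third} gives $|\Omega|\mu_3<13.56\pi$, compared with Kr\"oger's $24\pi$ and the conjectured $12\pi$.

Many refinements of \eqref{eq:classical} are known, for example \cite{Melas,HS,FLP}. They improve bounds for eigenvalue sums whose leading term is already sharp. To our knowledge none of them changes a constant in \eqref{eq:classical} uniformly in the domain and the index. For convex planar domains Filonov \cite{Filonov} proved $N\ge cW$ with $c=2\pi/(\sqrt3\,j_{0,1}^2)=.627\ldots$. Theorem~\ref{thm:constants} gives a larger constant without convexity. Freitas \cite{Freitas} deduced the Dirichlet inequality for exponentially many indices, as $d\to\infty$, from the Faber--Krahn inequality. The range in Theorem~\ref{thm:high} grows faster than any exponential.

\subsection*{Structure of the proof}
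For the Neumann bound we use Kr\"oger's plane waves as trial functions. On their span the form $\mu\int_\Omega|u|^2-\int_\Omega|\nabla u|^2$ is represented by a trace class operator with at most $N(\mu)$ positive eigenvalues. We compare its trace with its Hilbert--Schmidt norm. Such comparisons are standard in matrix analysis \cite{WS}. Here the domain enters the norm only through a probability measure, so the problem reduces to maximizing one explicit function of one variable (Sections~\ref{sec:traces} and~\ref{sec:neumann}).

For the Dirichlet bound we use a Hilbert--Schmidt operator with different Fourier multipliers on its two sides (Section~\ref{sec:dirichlet}). Unsymmetric factorizations of this kind also occur in Cwikel's method for Schr\"odinger operators; see \cite{HKRV}. In high dimensions the same probability measure cannot concentrate near the origin, and this gives Theorem~\ref{thm:high}.

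Theorem~\ref{thm:third} is independent of the other two. Folded trial functions were introduced by Nadirashvili \cite{Nadirashvili} and developed in \cite{GNP,Petrides,BH,FL}. We compose two folds and obtain the extra orthogonality conditions from a count modulo two (Section~\ref{sec:folds}).

\paragraph{Why the Neumann constant does not decay with $d$.}
Kr\"oger's bound amounts to dividing the trace by $\mu$, the largest value of $\mu-|\xi|^2$. The mean value of this function on the ball $|\xi|^2<\mu$ is only $2\mu/(d+2)$, and this causes his loss. Near the diagonal the Hilbert--Schmidt norm sees the typical value. Far from the diagonal the kernel is larger, but two translated balls then have very small overlap.

\medskip
Terminating decimals are exact rational numbers. Appendix~\ref{sec:margins} collects the numerical comparisons.

\part{Bounds for every index}

\section{Counting Neumann eigenvalues by two traces}\label{sec:traces}
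Let $\chi$ be the indicator of $\Omega$ and $\widehat\chi(\eta)=\int_\Omega e^{-i\eta\cdot x}dx$. By Plancherel's theorem,
\[
 d\nu_\Omega(\eta)=\frac{|\widehat\chi(\eta)|^2}{(2\pi)^d|\Omega|}\,d\eta
\]
is a probability measure. Fix $\delta\ge0$ and a unit vector $e_1$. For $h\ge0$ put
\[
 \Phi(h)=\int_{|\zeta+he_1|<1,\ |\zeta-he_1|<1}(1+\delta-|\zeta|^2+h^2)^2\,d\zeta .
\]
Thus $\Phi(h)=0$ for $h\ge1$.

\begin{proposition}\label{prop:traces}
At $\mu=1+\delta$,
\begin{equation}\label{eq:traces}
 \frac{N(\mu)}{W(\mu)}\ge
 \frac{\omega_d\,\bigl(\delta+2/(d+2)\bigr)^2}
 {(1+\delta)^{d/2}\int\Phi(|\eta|/2)\,d\nu_\Omega(\eta)} .
\end{equation}
\end{proposition}
\begin{proof}
Let $\mathbb B$ be the unit ball. Define $T_0,\dots,T_d:L^2(\mathbb B)\to L^2(\Omega)$ by
\[
 T_0f(x)=(2\pi)^{-d/2}\int_{\mathbb B}f(\xi)e^{i\xi\cdot x}\,d\xi,\qquad T_jf=\partial_jT_0f .
\]
These operators have bounded kernels, so they are Hilbert--Schmidt. Hence $X=\mu T_0^*T_0-\sum_{j\ge1}T_j^*T_j$ is self-adjoint and of trace class. It satisfies
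\[
 \langle Xf,f\rangle=\int_\Omega\bigl(\mu|T_0f|^2-|\nabla T_0f|^2\bigr).
\]
On the span of the eigenvectors of $X$ with positive eigenvalues, $T_0$ is injective and its nonzero images have Rayleigh quotient below $\mu$. By the min--max principle, $X$ has at most $N(\mu)$ positive eigenvalues. Their sum is at least $\tr X$, so Cauchy--Schwarz gives
\[
 \tr X\le\sqrt{N(\mu)}\,\|X\|_{\HS}.
\]
The trace is positive, since
\[
 \tr X=\frac{|\Omega|}{(2\pi)^d}\int_{\mathbb B}(\mu-|\xi|^2)\,d\xi
 =\frac{\omega_d|\Omega|}{(2\pi)^d}\Bigl(\delta+\frac2{d+2}\Bigr).
\]
The kernel of $X$ is $(2\pi)^{-d}(\mu-\xi\cdot\xi')\widehat\chi(\xi-\xi')$. Substitute $\xi=\zeta+\eta/2$ and $\xi'=\zeta-\eta/2$, for which $\xi\cdot\xi'=|\zeta|^2-|\eta|^2/4$. This gives
\[
 \|X\|_{\HS}^2=\frac{|\Omega|}{(2\pi)^d}\int\Phi(|\eta|/2)\,d\nu_\Omega(\eta).
\]
Combining the last three displays proves \eqref{eq:traces}.
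\end{proof}

\begin{lemma}\label{lem:derivative}
Write $w(u)=\sqrt{1-u^2}$ and $I(h)=\int_h^1w(u)^{d+1}du$. For $0<h<1$,
\begin{equation}\label{eq:derivative}
 \Phi'(h)=2\omega_{d-1}\Bigl[\frac{8hI(h)}{d+1}-(\delta+2h^2)^2w(h)^{d-1}\Bigr].
\end{equation}
Together with $\Phi(1)=0$ this determines $\Phi$.
\end{lemma}
\begin{proof}
Write $\zeta=(x,y)\in\R\times\R^{d-1}$ and $u=|x|+h$. The region of integration is $h\le u<1$, $|y|<w(u)$. The integrand is $(w(u)^2-|y|^2+\delta+2uh)^2$. Integration in $y$ gives
\[
 \Phi(h)=2\omega_{d-1}\int_h^1w^{d-1}
 \Bigl[\frac{8w^4}{(d+1)(d+3)}+\frac{4(\delta+2uh)w^2}{d+1}+(\delta+2uh)^2\Bigr]du .
\]
Differentiate in $h$ and use
\[
 \int_h^1uw^{j}\,du=\frac{w(h)^{j+2}}{j+2},\qquad
 \int_h^1u^2w^{d-1}\,du=\frac{hw(h)^{d+1}+I(h)}{d+1}.
\]
The terms containing $w(h)^{d+3}$ and $w(h)^{d+1}$ cancel, and \eqref{eq:derivative} remains.
\end{proof}

\section{The Neumann constants}\label{sec:neumann}
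By scaling, any $\mu>0$ may be taken to be $1+\delta$. In this section we replace the integral in \eqref{eq:traces} by $\max\Phi$.

\subsection{Two dimensions}
Take $\delta=1/4$, $\theta=\arccos h$ and $w=w(h)$. Then $I=3\theta/8-h(5-2h^2)w/8$, and Lemma~\ref{lem:derivative} gives
\begin{gather*}
 \Phi(h)=\Bigl(\frac{31}{24}+2h^2\Bigr)\theta+hw\Bigl(\frac{25}{24}-\frac{19}9h^2-\frac{20}9h^4\Bigr),\\
 \Phi'(h)=wD(h),\qquad D(h)=\frac{4h\theta}{w}-\frac14-\frac{32}3h^2-\frac{40}3h^4 .
\end{gather*}
The function $D$ is concave on $[0,1)$, because
\[
 \frac{h\theta}{w}=\int_0^\infty\frac{h\,dt}{1+t^2+2ht}
\]
and each integrand is concave in $h$. Substitution gives
\[
 D(0)=-\tfrac14,\qquad D(.3)>.27,\qquad .056<D(.35)<.057,\qquad D(.4)<-.27 .
\]
Thus $\Phi$ first decreases, then increases up to a point $h_*\in(.35,.4)$, and then decreases. Concavity also gives $D\le D(.35)$ on $[.35,.4]$. Since $\Phi(0)=31\pi/48<2.03$ and $\Phi(.35)<2.111$,
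\[
 \max\Phi<2.111+.05(.057)<2.114 .
\]
The right side of \eqref{eq:traces} therefore exceeds $9\pi/(20\cdot2.114)>2/3$.

\subsection{Three dimensions}
Take $\delta=1/5$. Lemma~\ref{lem:derivative} gives
\[
 \frac{\Phi(h)}\pi=\frac47+\Bigl(-\frac2{25}h+\frac{16}{15}h^2-\frac{46}{25}h^3\Bigr)
 +\Bigl(-\frac{56}{75}h^5+\frac{36}{35}h^7\Bigr).
\]
The first bracket has its maximum on $[0,1]$ at the larger root $h=.344\ldots$ of its derivative, and this maximum is below $.025$. The second bracket is nonpositive on $[0,.8]$. On $[.8,1]$ the first bracket is below $-.32$ and the second is below $.29$. Hence $\max\Phi<.597\pi$. The right side of \eqref{eq:traces} exceeds
\[
 \frac{(4/3)(3/5)^2}{(6/5)^{3/2}(.597)}>.61>\frac35 .
\]

\subsection{Four or more dimensions}
Take $\delta=0$ and put $n=d+2$. Define
\[
 \varphi(x)=\frac{e^{-x^2/2}}{\sqrt{2\pi}},\qquad Q(x)=\int_x^\infty\varphi,\qquad
 G(x)=(x^3+2x)\varphi(x)+(x^2+2)Q(x).
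\]

\begin{lemma}\label{lem:gaussian}
For $d\ge4$ and $h\ge0$,
\[
 \Phi(h)\le\frac{8\omega_dC_n}{n^2}\,G(\sqrt n\,h),
\]
where $C_n<1.115$, and $C_n<1.028$ if $n\ge28$. For $x\ge0$ one has $G(x)<1.211$ and $G(x)<3.21e^{-x^2/4}$.
\end{lemma}
\begin{proof}
Put $p(u)=(\omega_{n-1}/\omega_n)(1-u^2)^{(n-1)/2}$. For $0\le h\le1$,
\begin{equation}\label{eq:Phi-p}
 \Phi(h)=\frac{8\omega_d}{n}\Bigl[h^3p(h)+\int_h^1(h^2+2u^2)p(u)\,du\Bigr].
\end{equation}
Indeed both sides vanish at one. Their derivatives agree by \eqref{eq:derivative} and the identity $\omega_{n-1}/\omega_n=n\omega_{d-1}/((d+1)\omega_d)$.

The function $(1-u^2)^{(n-1)/2}e^{nu^2/2}$ is largest at $u^2=1/n$. Its logarithm there is
\[
 \sum_{j\ge1}\frac1{2j(j+1)n^j}\le\frac1{4(n-1)} .
\]
Consequently $p(u)\le C_n\sqrt n\,\varphi(\sqrt n\,u)$ with
\[
 C_n=\sqrt{\frac{2\pi}n}\,\frac{\omega_{n-1}}{\omega_n}\,e^{1/(4(n-1))}
 \le\sqrt{1+\frac1n}\;e^{1/(4(n-1))}.
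\]
The last step is $\Gamma(x+1)\le\sqrt{x+1/2}\,\Gamma(x+1/2)$ at $x=n/2$, which follows from log-convexity. The upper bound decreases in $n$. It is below $1.115$ at $n=7$ and below $1.028$ at $n=28$. At $n=6$ the value $\omega_5/\omega_6=16/(5\pi)$ gives $C_6<1.1$. Inserting the bound for $p$ in \eqref{eq:Phi-p} proves the first assertion.

Next, $G'(x)=x(2Q-x^3\varphi)$. Since $Q/\varphi$ decreases, $G'$ changes sign once on $(0,\infty)$. The factor $2Q-x^3\varphi$ decreases on $[1,1.1]$. It lies in $(0,.0754)$ at $1$ and is negative at $1.1$. Hence
\[
 \max G\le G(1)+.1(1.1)(.0754)<1.211,
\]
using $G(1)=3(\varphi(1)+Q(1))<1.202$.

Finally $Q(x)\le e^{-x^2/2}/2$. Maximizing the three resulting terms separately gives
\[
 e^{x^2/4}G(x)\le\frac{(6/e)^{3/2}+2(2/e)^{1/2}}{\sqrt{2\pi}}+2e^{-1/2}<3.21 .\qedhere
\]
\end{proof}

By \eqref{eq:traces} and Lemma~\ref{lem:gaussian},
\begin{equation}\label{eq:G-bound}
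 \frac{N(1)}{W(1)}\ge\Bigl(2C_n\int G(\sqrt n\,|\eta|/2)\,d\nu_\Omega(\eta)\Bigr)^{-1}.
\end{equation}
Since $2(1.115)(1.211)<e$, this completes the Neumann part of Theorem~\ref{thm:constants}.

\section{The Dirichlet constant}\label{sec:dirichlet}
By scaling take $\mu=1$. We extend functions in $H^1_0(\Omega)$ by zero.

\begin{proposition}\label{prop:dirichlet}
Let $\alpha\ge0$ be a bounded measurable function with compact support. Suppose that $\alpha(\xi)+|\xi|^2-1$ has a positive lower bound, and let $\beta(\xi)$ be its reciprocal. Then
\[
 \frac{N^D(1)}{W(1)}\le\frac1{\omega_d}\sup_{\eta}C(\eta),\qquad
 C(\eta)=\int\alpha(\xi)\beta(\xi+\eta)\,d\xi .
\]
\end{proposition}
\begin{proof}
Let $E$ be spanned by the Dirichlet eigenfunctions with eigenvalue at most one. Every $u\in E$ satisfies $\int(|\xi|^2-1)|\widehat u|^2\le0$, that is,
\[
 \int\alpha|\widehat u|^2\ge\int\beta^{-1}|\widehat u|^2 .
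\]
Choose a basis $(u_j)$ of $E$ for which the functions $f_j=\beta^{-1/2}\widehat u_j$ are orthonormal in $L^2(\R^d)$. Let $Y$ be the operator with kernel
\[
 (2\pi)^{-d}\alpha(\xi)^{1/2}\,\widehat\chi(\xi-\xi')\,\beta(\xi')^{1/2}.
\]
Since $\chi u_j=u_j$, we have $Yf_j=\alpha^{1/2}\widehat u_j$, and so $\|Yf_j\|\ge1$. Therefore
\[
 \dim E\le\|Y\|_{\HS}^2=\frac{|\Omega|}{(2\pi)^d}\int C(-\eta)\,d\nu_\Omega(\eta).\qedhere
\]
\end{proof}

\paragraph{The classical bound and its perturbation.}
Put $\sigma=2/d$ and $m(\xi)=1+\sigma-|\xi|^2$, with positive and negative parts $m_\pm\ge0$. The choice $\alpha_0=m_+$ gives $\beta_0=1/(\sigma+m_-)$. Let $C_0$ be the corresponding function $C$. It is the convolution of two radially nonincreasing functions, so it is radially nonincreasing. Moreover
\[
 C_0(\eta)<C_0(0)=\sigma^{-1}\int m_+=\omega_d\Bigl(1+\frac2d\Bigr)^{d/2}\qquad(\eta\ne0).
\]
Thus this choice recovers \eqref{eq:classical}, and the supremum is attained only at the origin.

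Let $A=\{|\xi|^2<2/5\}$ and $\alpha=\alpha_0+\epsilon\mathbf1_A$ with $\epsilon>0$. Then
\[
 \beta=\beta_0-\frac{\epsilon}{\sigma(\sigma+\epsilon)}\mathbf1_A\le\frac1\sigma,
\]
and hence
\[
 C(\eta)\le C_0(\eta)+\frac{\epsilon|A|}\sigma
 -\frac{\epsilon}{\sigma(\sigma+\epsilon)}\int_Am_+(\xi-\eta)\,d\xi .
\]
The mean of $m(\xi-\eta)$ over $A$ is $\sigma+\kappa-|\eta|^2$, where $\kappa=1-2d/(5d+10)>3/5$. Using $m_+\ge0$ and $m_+\ge m$ we obtain
\begin{equation}\label{eq:perturbed}
 C(\eta)\le C_0(\eta)+\frac{\epsilon|A|}\sigma
 \min\Bigl\{1,\frac{\epsilon+|\eta|^2-\kappa}{\sigma+\epsilon}\Bigr\}.
\end{equation}
If $\epsilon\le1/4$ and $|\eta|\le1/2$, the minimum is at most $-.1/(\sigma+\epsilon)$. If $|\eta|\ge1/2$, then $C(\eta)\le C_0(e_1/2)+\epsilon|A|/\sigma$. For a sufficiently small $\epsilon$, depending only on $d$, we conclude that $\sup C<C_0(0)$. This proves the existence of $\varepsilon_d$.

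\paragraph{The planar constant.}
Let $d=2$ and $\epsilon=1/4$, and write $r=|\eta|$ and $C_0(\eta)=\pi(2-L(r))$. Then $L$ is nonnegative and nondecreasing, and \eqref{eq:perturbed} reads
\begin{equation}\label{eq:planar-D}
 C(\eta)/\pi\le2-L(r)+\min\{.1,\ .08r^2-.044\}.
\end{equation}
On the support of $m_+$ we have $m_-(\xi+\eta)\le2\sqrt2\,r+r^2$. Hence
\[
 \pi L(r)=\int m_+(\xi)\frac{m_-(\xi+\eta)}{1+m_-(\xi+\eta)}\,d\xi
 \ge\frac{\int m_+(\xi)m_-(\xi+\eta)\,d\xi}{1+2\sqrt2\,r+r^2}.
\]
Let $r\le1$ and $\eta=re_1$. Keep only the points $\xi=(c-v,y)$ with $|y|\le1$, $c=\sqrt{2-y^2}$ and $0<v<r$. On each horizontal line the last integral is
\[
 \int_0^rv(2c-v)(r-v)(2c+r-v)\,dv=\frac23c^2r^3-\frac{r^5}{30}.
\]
Integration in $y$ gives at least $(20/9-1/15)r^3>.686\pi r^3$. Thus
\[
 L(r)\ge\frac{.686r^3}{1+2\sqrt2\,r+r^2}\qquad(0\le r\le1).
\]
The function $r/(1+2\sqrt2\,r+r^2)$ increases on $[0,1]$. Evaluating it at $.22$ shows that $L(r)\ge.09r^2$ on $[.22,1]$. Also $L(1)>.142$.

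For $r\le.22$ the right side of \eqref{eq:planar-D} is at most $1.956+.08(.22)^2<1.96$. For $.22\le r\le1$ it is at most $1.956$. For $r\ge1$ it is at most $1.958$. Therefore $N^D\le1.96W$, and Theorem~\ref{thm:constants} is proved.

\part{The conjectured constant}

\section{P\'olya's inequalities in high dimensions}\label{sec:high}
The estimates above allowed $\nu_\Omega$ to be any probability measure. We now use the volume of $\Omega$ to limit its mass near the origin. Put
\[
 H_\Omega(t)=\int e^{-t|\eta|^2}d\nu_\Omega(\eta)
 =\frac1{|\Omega|}\int_\Omega\!\int_\Omega\frac{e^{-|x-y|^2/(4t)}}{(4\pi t)^{d/2}}\,dx\,dy .
\]

\begin{lemma}\label{lem:heat}
If $|\Omega|=\omega_d\rho^d$, then $H_\Omega(t)\le\bigl(1+dt/(2\rho^2)\bigr)^{-d/2}$.
\end{lemma}
\begin{proof}
By the Riesz rearrangement inequality \cite[Theorem~3.7]{LL}, we may take $\Omega$ to be the ball $B_\rho$. For $|z|<2\rho$, the set $B_\rho\cap(B_\rho+z)$ lies in a ball of radius $(\rho^2-|z|^2/4)^{1/2}$. Its relative volume is therefore at most $e^{-d|z|^2/(8\rho^2)}$. Integrate this bound against the heat kernel in $z$.
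\end{proof}

\begin{lemma}\label{lem:two-sided}
For $d\ge26$ and $\mu>0$,
\[
 W(\mu)\le6.6\,N(\mu)\,H_\Omega\Bigl(\frac{d+2}{16\mu}\Bigr),\qquad
 N^D(\mu)\le e^2\,W(\mu)\,H_\Omega\Bigl(\frac d{8\mu}\Bigr).
\]
\end{lemma}
\begin{proof}
By scaling take $\mu=1$. The first inequality follows from \eqref{eq:G-bound} and the Gaussian bound on $G$ in Lemma~\ref{lem:gaussian}, since $2(1.028)(3.21)<6.6$.

For the second put $\Lambda=1+4/d$ and $K(\xi)=(\Lambda-|\xi|^2)_+/(\Lambda-1)$. Let $Y$ be the compression to $L^2(\Omega)$ of the Fourier multiplier $K$. We have $K\ge1+(1-|\xi|^2)/(\Lambda-1)$. Thus $\langle Yu,u\rangle\ge\|u\|^2$ for every Dirichlet eigenfunction with eigenvalue at most one. Consequently
\[
 N^D(1)\le\|Y\|_{\HS}^2=\frac{|\Omega|}{(2\pi)^d}
 \iint K(\zeta+\eta/2)K(\zeta-\eta/2)\,d\zeta\,d\nu_\Omega(\eta).
\]
By the arithmetic--geometric mean inequality, the integrand is at most $(\Lambda-|\eta|^2/4-|\zeta|^2)_+^2/(\Lambda-1)^2$. The integral of this bound in $\zeta$ is
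\[
 \omega_d\,\frac{d+4}{2(d+2)}\,\Lambda^{d/2}\Bigl(1-\frac{|\eta|^2}{4\Lambda}\Bigr)_+^{d/2+2}
 \le\omega_d\,e^2e^{-d|\eta|^2/8}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Choose $\mu$ with $W(\mu)=k$, and write $|\Omega|=\omega_d\rho^d$. The assumption on $k$ and Stirling's inequality give
\[
 \mu\rho^2=4k^{2/d}\,\Gamma(d/2+1)^{4/d}
 \le\frac{d^3}{25e^2}(\pi d)^{2/d}e^{2/(3d^2)}<\frac{d^3}{128}.
\]
For the last step, the factor $(\pi d)^{2/d}e^{2/(3d^2)}$ decreases in $d$ and is below $1.41$ at $d=26$.

Apply Lemma~\ref{lem:heat} and $\log(1+y)\ge y-y^2/2$. We obtain
\begin{align*}
 -\log H_\Omega\Bigl(\frac{d+2}{16\mu}\Bigr)
 &\ge\frac d2\log\Bigl(1+\frac{4(d+2)}{d^2}\Bigr)
 \ge2-\frac{16}{d^2}-\frac{16}{d^3}>\log7,\\
 -\log H_\Omega\Bigl(\frac d{8\mu}\Bigr)
 &\ge\frac d2\log\Bigl(1+\frac8d\Bigr)\ge4-\frac{16}d>3 .
\end{align*}
Lemma~\ref{lem:two-sided} now gives $N^D(\mu)<k<N(\mu)$. Hence $\mu_k<\mu<\lambda_k$.
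\end{proof}

\section{Two folds and the third Neumann eigenvalue}\label{sec:folds}

\subsection{A count modulo two}
Let $\mathbb D$ be the closed unit ball of $\R^d$. For a unit vector $p$ let $R_p$ be the reflection in $p^\perp$. For $v\in\mathbb D\setminus\{0\}$ put $p=v/|v|$ and $t=1-|v|$. Define the \emph{fold}
\[
 \tau_v(x)=x-2(x\cdot p-t)_+\,p\qquad(x\in\mathbb D),
\]
and let $\tau_0$ be the identity. We call the hyperplane $x\cdot p=t$ its \emph{crease}. Since $|\tau_vx|\le|x|$ and $|\tau_vx-x|\le2|v|$, each fold maps $\mathbb D$ into itself, and $(v,x)\mapsto\tau_vx$ is continuous. A fold is at most two-to-one. It identifies two distinct points exactly when its crease is their perpendicular bisector.

Put $F_{v,w}=\tau_w\circ\tau_v$. We have $\tau_{-p}=R_p\tau_p$ for $|p|=1$, and $\tau_{Ow}O=O\tau_w$ for orthogonal $O$. Hence
\begin{equation}\label{eq:fold-symmetry}
 F_{-p,R_pw}=R_pF_{p,w},\qquad F_{v,-q}=R_qF_{v,q}\qquad(|p|=|q|=1).
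\end{equation}

\begin{lemma}\label{lem:zero}
Let $s:\mathbb D\times\mathbb D\to\R^d\times\R^d$ be continuous. Suppose that
\begin{equation}\label{eq:section}
 s(-p,R_pw)=R_ps(p,w),\qquad s(v,-q)=R_qs(v,q)\qquad(|p|=|q|=1),
\end{equation}
where the reflections act on both components. Then $s$ has a zero.
\end{lemma}
\begin{proof}
Identifying $(v,q)$ with $(v,-q)$ turns $\mathbb D\times\mathbb D$ into $\mathbb D\times\mathbb{RP}^d$. The map $(p,[w])\mapsto(-p,[R_pw])$ is a free involution of the boundary of this manifold. Gluing by it gives a closed manifold $M$ of dimension $2d$.

Glue the fibers $\R^d\times\R^d$ by $R_q$ and $R_p$, respectively. The two gluings are compatible at the corners because $R_{R_pq}R_p=R_pR_q$. We obtain a vector bundle of rank $2d$ over $M$ whose sections are the maps satisfying \eqref{eq:section}. It suffices to find one section with an odd number of zeros, all nondegenerate. The Euler number of the bundle modulo two is then nonzero, so every continuous section has a zero \cite[Chapter~5]{Hirsch}.

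Take $x_0=0$, $x_1=e_1/5$ and $x_2=3e_1/5$. By \eqref{eq:fold-symmetry},
\[
 s_0(v,w)=\bigl(F_{v,w}x_1-F_{v,w}x_0,\ F_{v,w}x_2-F_{v,w}x_0\bigr)
\]
is a section. At a zero the three points have the same image. Since folds are at most two-to-one, $\tau_v$ must identify exactly one pair, and $\tau_w$ must identify the two remaining images. The possibilities, in the first coordinate, are
\[
\begin{array}{c|c|c|c}
 \text{pair}&\text{first crease}&\text{remaining images}&\text{second crease}\\\hline
 x_0,x_1&1/10&0,\ -2/5&-1/5\\
 x_0,x_2&3/10&0,\ 1/5&1/10\\
 x_1,x_2&2/5&0,\ 1/5&1/10
\end{array}
\]
No crease passes through the origin. Each row therefore gives exactly one zero, which lies in the interior of $\mathbb D\times\mathbb D$. No point being folded lies on the corresponding crease, so $s_0$ is smooth near these zeros.

To check nondegeneracy, note that the mirror image of a fixed point is a local diffeomorphism as a function of the mirror, provided the point is not on the mirror. Its inverse takes the perpendicular bisector. Let $x_i,x_j$ be the pair in a given row and $x_l$ the third point. After a linear change, the components of $s_0$ are $Fx_j-Fx_i$ and $Fx_l-Fx_i$, with $F=F_{v,w}$.

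Near the zero the first component equals $O(w)(\tau_vx_j-\tau_vx_i)$ with $O(w)$ orthogonal. At the zero its derivative in $w$ vanishes. Its derivative in $v$ is invertible, since $\tau_v$ fixes one of $x_i,x_j$ and reflects the other. For the same reason the derivative of the second component in $w$ is invertible. The Jacobian is block triangular and invertible. Thus $s_0$ has exactly three zeros, all nondegenerate.
\end{proof}

\subsection{The trial field}
\begin{proof}[Proof of Theorem~\ref{thm:third}]
By scaling assume $\Omega\subset\mathbb D$. Choose $R$ with $4|B_R|=|\Omega|$ and put $\mu=\mu_1(B_R)$. Let $g(r)x_j/r$, $1\le j\le d$, be the corresponding eigenfunctions, with $g>0$ on $(0,R]$. Extend $g$ by the constant $g(R)$ for $r>R$, and set $U(y)=g(|y|)y/|y|$. Weinberger \cite{Weinberger} proved that $g$ is nondecreasing and that $g'^2+(d-1)g^2/r^2$ is nonincreasing. Therefore
\[
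 Z(r)=g'(r)^2+(d-1)\frac{g(r)^2}{r^2}-\mu g(r)^2
\]
is nonincreasing. Also $|\nabla U|^2-\mu|U|^2=Z(|y|)$ and $\int_{B_R}Z(|y|)\,dy=0$.

For $F=F_{v,w}$, the set $\Omega$ splits into at most four pieces on each of which $F$ is a Euclidean isometry. Let $\Gamma_g$ be a primitive of $g$. The function
\[
 a\longmapsto\int_\Omega\Gamma_g(|F(x)-a|)\,dx
\]
tends to infinity with $|a|$, uniformly in $(v,w)$. It is strictly convex. Indeed $\Gamma_g(|y|)$ is convex, it is strictly convex on every line missing the origin, and the preimage of a line under $F$ has measure zero. Its unique minimizer $a(F)$ depends continuously on $(v,w)$ and satisfies $a(OF)=Oa(F)$ for orthogonal $O$. The Lipschitz field
\[
 V_{v,w}(x)=U\bigl(F_{v,w}(x)-a(F_{v,w})\bigr)
\]
has mean zero on $\Omega$, by the equation for the minimizer.

Choose an orthogonal basis of real Neumann eigenfunctions $u_0,u_1,\ldots$ with $u_0$ constant. By \eqref{eq:fold-symmetry}, the map
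\[
 s(v,w)=\Bigl(\int_\Omega u_1V_{v,w},\ \int_\Omega u_2V_{v,w}\Bigr)
\]
satisfies \eqref{eq:section}. Lemma~\ref{lem:zero} gives a field $V=V_{v,w}$ all of whose components are orthogonal to $u_0,u_1,u_2$. Hence $\int_\Omega|\nabla V|^2\ge\mu_3(\Omega)\int_\Omega|V|^2$.

On the other hand, change variables by the isometry on each of the four pieces. Since $Z$ is nonincreasing,
\begin{align*}
 \int_\Omega\bigl(|\nabla V|^2-\mu|V|^2\bigr)
 &\le Z(R)|\Omega|+4\int_{\R^d}\bigl(Z(|y|)-Z(R)\bigr)_+dy\\
 &=Z(R)\bigl(|\Omega|-4|B_R|\bigr)=0 .
\end{align*}
The field $V$ is not zero, so $\mu_3(\Omega)\le\mu_1(B_R)$. This is the stated inequality.

It implies the Neumann inequality in \eqref{eq:polya} at $k=3$ whenever
\[
 \omega_d^2\Bigl(\frac{\mu_1(B_1)}{4\pi^2}\Bigr)^{d/2}\le\frac34 .
\]
For $d=3$ the test function $(1-|x|^2/3)x_1$ gives $\mu_1(B_1)\le360/83<9/2$. The left side is then below $2(9/2)^{3/2}/(9\pi)<.68$.

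For $d\ge4$ the test function $x_1$ gives $\mu_1(B_1)\le d+2$. Put $a_d=\omega_d^2((d+2)/4\pi^2)^{d/2}$. Then $a_3<.8$ and $a_4=9/16$. For $d\ge3$,
\[
 \frac{a_{d+2}}{a_d}=\frac{d+4}{(d+2)^2}\Bigl(\frac{d+4}{d+2}\Bigr)^{d/2}
 \le\frac{7e}{25}<.77 .
\]
Thus $a_d<3/4$ for every $d\ge4$.
\end{proof}

\appendix
\section{Numerical assertions and margins}\label{sec:margins}
Each entry is a substitution in a displayed formula. The planar Neumann row uses
\[
 \arccos(.3)=1.26610\ldots,\qquad\arccos(.35)=1.21322\ldots,\qquad\arccos(.4)=1.15927\ldots.
\]
The row for $d\ge4$ uses
\[
 \varphi(1)=.24197\ldots,\quad Q(1)=.15865\ldots,\quad
 \varphi(1.1)=.21785\ldots,\quad Q(1.1)=.13566\ldots.
\]

\begin{center}\small
\begin{tabular}{@{}lll@{}}\toprule
Case & Bound obtained & Bound required\\\midrule
Neumann, $d=2$ & $\max\Phi<2.114$ & $27\pi/40=2.1205\ldots$\\
Neumann, $d=3$ & $\max\Phi<.597\pi$ & $.8(6/5)^{-3/2}\pi=.6085\ldots\pi$\\
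Neumann, $d\ge4$ & $2C_n\max G<2.701$ & $e=2.718\ldots$\\
Dirichlet, $d=2$ & $\sup C/\pi<1.9599$ & $1.96$\\
Range of $\mu$, $d\ge26$ & $\mu\rho^2<d^3/131$ & $d^3/128$\\
Neumann, $d\ge26$ & $H_\Omega<1/7$ & $1/6.6$\\
Dirichlet, $d\ge26$ & $H_\Omega<e^{-3}$ & $e^{-2}$\\
Third eigenvalue, $d\ge3$ & $\omega_d^2(\mu_1(B_1)/4\pi^2)^{d/2}<.68$ & $.75$\\\bottomrule
\end{tabular}
\end{center}

\end{document}
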